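# The tunneling rate of magnetic wells, and a conjecture of Zelditch

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the logarithmic order of tunneling between two mirror-symmetric, purely magnetic wells, for typical nondegenerate fields in every even dimension. Almost surely, the splitting of the two lowest eigenvalues of the Bochner Laplacian on $L^p$ lies between $e^{-C\Lambda}$ and $e^{-c\Lambda}$. Here $\Lambda=p$ for analytic fields and $\Lambda=p^{s/(2s-1)}$ for Gevrey-$s$ fields. For smooth fields the threshold is $\sqrt{p\log p}$. The same law holds for Bergman kernels off the diagonal. We also disprove Zelditch's conjecture that exponential decay of Bergman kernels forces the metric to be real analytic.

## 1. Introduction

Let $X$ be a compact connected real-analytic manifold of dimension $2n$, with a smooth metric $g$. Let $L$ be a Hermitian line bundle with a connection of curvature $-iB$, where $B$ is nondegenerate. On $L^p$ put
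$$H=p^{-1}\nabla^*\nabla ,$$
with eigenvalues $\lambda_1\le\lambda_2\le\cdots$. The wells are the minima of $\tau=\frac12\operatorname{Tr}|B|$.

We write $P$ for either of two projections:

- the spectral projection of $Q=H-\tau$ on its eigenvalues of size $O(1/p)$, as in [K1];
- the Bergman projection onto the kernel of $Q=p^{-1}\bar\partial^*\bar\partial$, when $X$ is complex, $g$ is Hermitian and $L$ is holomorphic and positive (the *holomorphic setting*).

### Previous results

**Wells.** Kordyukov [K1] proved that eigensections of Toeplitz operators $PfP$ are $O(e^{-c\sqrt p})$ in the forbidden region. The same bound holds for $H$ [HM, K2, K3]. Decay like $e^{-cp}$ is known for analytic Kähler Toeplitz operators [D] and for a class of analytic magnetic wells in the plane [GRV].

Helffer and Mohamed [HM, Remark 3.4] posed the problem of tunneling between purely magnetic wells, and suggested the order $e^{-C\sqrt p}$. Splittings of order $e^{-Sp}$ have since been established in the plane, for radial wells [FMR] and for partially analytic fields with two mirror symmetries and a suitable complex path between the wells [FGMR]. I know of no lower bound for such wells in higher dimension, or for general smooth fields. Lower bounds are delicate: for electric wells in a constant field, tunneling can vanish exactly [FSW1], although it is bounded below for most couplings [FSW2].

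**Bergman kernels.** In the holomorphic setting, for $x\ne y$, Christ [C2] proved $|P(x,y)|=O(e^{-A\sqrt{p\log p}})$ for every $A$. He showed by examples with continuous symmetry that this is optimal [C1]. Hezari and Xu [HX] proved the upper bound $\exp(-cp^{s/(2s-1)})$ for Gevrey metrics.

Zelditch asked which behaviour is typical (see [C2]). He also conjectured that decay like $e^{-cp}$ holds only for analytic metrics. Christ [C3] proved this for potentials on $\mathbb C^n$ that depend only on $\operatorname{Re}z$.

### Regularity classes

A *weight* is a continuous nondecreasing function $w\ge0$ on $[0,\infty)$ of one of two kinds:

- $w(t)=t$;
- for large $t$, $w(t)/\log t$ is nondecreasing and unbounded, and $w(t)/t^\theta$ is nonincreasing for some $\theta\in(0,1)$.

Define $\Lambda=\Lambda_p$ as the large solution of
$$\boxed{\Lambda^2=p\,w(\Lambda).}$$

A smooth function $f$ is *$w$-regular* if the following holds, locally uniformly in $x$, for all large $t$. On the complex ball of radius $c\,w(t)/t$ about $x$ there is a holomorphic $F$ with $|F|\le C$, and with $|f-F|\le e^{-cw(t)}$ at real points. This property is preserved by analytic coordinate changes and by composition with analytic maps. It applies to tensors componentwise.

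Taylor polynomials of degree about $t^{1/s}$, or $2\ell(t)$ in the last row, give:

| class of $f$ | $w(t)$ | $\Lambda$ |
|---|---|---|
| analytic | $t$ | $p$ |
| Gevrey $s>1$ | $t^{1/s}$ | $p^{s/(2s-1)}$ |
| $C^\infty$ | $\ell(t)\log t$, with $\ell\uparrow\infty$ slowly enough | $\asymp\sqrt{\ell(\Lambda)\,p\log p}$ |

### New results

**Theorem A (decay).** Let $U\subset X$ be open. Suppose that $g$ and $B$ are $w$-regular *near $\partial U$*. Each of the following holds for some $c>0$ and all large $p$.

1. Fix $E<\min_{\bar U}\tau$. If $Hu=\lambda u$ and $\lambda\le E$, then $\|u\|_{L^2(U)}\le e^{-c\Lambda}\|u\|$.
2. Fix a compact $K$ disjoint from $\bar U$. Then $\|1_UP1_K\|\le e^{-c\Lambda}$.
3. Fix a real smooth $f$, $w$-regular near $\partial U$, and $E<\min_{\bar U}f$. If $Pu=u$, $Pfu=\lambda u$ and $\lambda\le E$, then $\|u\|_{L^2(U)}\le e^{-c\Lambda}\|u\|$.

We call the data a *mirror double well* if two conditions hold. First, an isometric involution $\sigma$ lifts to an antilinear isometric involution of $L$ preserving the connection. Second, $\tau$ attains its minimum at exactly two points, $x_+$ and $x_-=\sigma x_+$, and these minima are nondegenerate. The model is a planar field whose strength is even in one coordinate.

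Let $g$ be analytic. Let $(e_k)$ be a real orthonormal basis of the 1-forms with $\sigma^*e=-e$, consisting of eigenforms, $\Delta e_k=\omega_k^2e_k$. With $\xi_k$ independent and uniform on $[-1,1]$, put
$$a_\xi=\varepsilon\sum_k\xi_k\,e^{-w(\omega_k)}e_k. \tag{1}$$
For $w=t^{1/s}$ this is a random Gevrey-$s$ potential.

**Theorem B (the tunneling law).** Take any mirror double well with $g$ analytic and $B$ $w$-regular, and fix $\varepsilon>0$ small. There are $c,C>0$ such that, for the connection $\nabla^L-ia_\xi$, almost surely
$$e^{-C\Lambda}\le\lambda_2-\lambda_1\le e^{-c\Lambda}\qquad\text{for all large }p .$$
The upper bound holds for every $\xi$.

**Theorem C (typical Bergman kernels).** In the holomorphic setting, fix an analytic $g$ and a metric $h$ on $L$ with $w$-regular curvature. Define $a_\xi$ by (1) using all scalar eigenfunctions, with $\varepsilon>0$ small. For any $x_0\ne y_0$ there are $c,C>0$ such that, for the metric $he^{-a_\xi}$, almost surely
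$$e^{-C\Lambda}\le|P(x_0,y_0)|\le e^{-c\Lambda}\qquad\text{for all large }p .$$

**Corollary D (smooth data).** Fix an analytic $g$. Every smooth mirror double well has splitting $O(e^{-A\sqrt{p\log p}})$ for all $A$. Given any sequence $A_p\to\infty$, the inequality
$$\lambda_2-\lambda_1>e^{-A_p\sqrt{p\log p}}$$
holds for all large $p$ on a $C^\infty$-dense set of mirror double wells. It holds for infinitely many $p$ on a residual set. The same statements hold for $|P(x_0,y_0)|$ and smooth positive metrics.

So the order suggested in [HM] never occurs for these wells, but it is generically correct up to a logarithmic factor in the exponent.

**Theorem E (Zelditch's conjecture is false).** Let $L$ be ample on a compact complex manifold $X$. Let $Z\subset X$ be nonempty, closed and totally disconnected. There is a smooth positive metric on $L$, failing to be analytic exactly on $Z$, such that for every $\delta>0$
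$$|P(x,y)|\le C_\delta e^{-c_\delta p}\qquad\text{when }d(x,y)\ge\delta .$$
If $Z$ is a point, one can even have $|P(x,y)|\le Cp^ne^{-cp\,d(x,y)^2}$ on all of $X\times X$. Here $g$ may be any analytic Hermitian metric, or the Kähler metric given by the curvature.

An explicit example on $\mathbb{CP}^1$ is the potential $\log(1+|z|^2)+\varepsilon e^{-1/|z|^2}$.

The constants $c$ and $C$ in Theorems B and C are not identified. The lower bound for the splitting is proved only for mirror symmetry.

### Method

For upper bounds we approximate the data by analytic data on small balls and iterate, as in [C2, HX]. Those papers rely on the analytic hypoellipticity theorem of Tartakoff and Treves [Ta, Tr]. We prove a more general local estimate directly, with a weight that depends on angular momentum. Analyticity in an angle was used for magnetic decay by Erdős [E].

The main new argument is the lower bound. We maximize a weighted amplitude over both position and complex perturbations of the field. A small scatterer at the maximum would push amplitude further forward, so the maximum must already be near the target. A Remez inequality then turns one good perturbation into an almost sure statement. Holomorphic dependence on a parameter plays a related role in [FSW2].

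Throughout, $p$ is large, $D(x,r)$ is a real ball, and $\|\cdot\|_U$ is the $L^2(U)$ norm. Note that $\sqrt p\le\Lambda\le p$ and $\log p=o(w(\Lambda))$.

## 2. Decay across a barrier

We allow sections to take values in an auxiliary Hilbert space. Put $Ju=(u,p^{-1/2}\nabla u)$, and consider forms
$$q(u,v)=\int\langle\mathsf a\,Ju,Jv\rangle$$
with a bounded operator-valued coefficient $\mathsf a$. In a chart, $\mathsf a$ absorbs the metric and the volume density.

A *solution* in $\Omega$ satisfies $q(u,v)=0$ for all $v\in H_0^1(\Omega)$. We call $q$ *stable* on $\Omega$ if, with $M$ independent of $p$,
$$\|Jf\|\le M\sup\{|q(f,v)|:v\in H^1(X),\ \|Jv\|\le1\},\qquad f\in H^1_0(\Omega).$$

We start with a model on the unit ball $D\subset\mathbb R^{2n}=\mathbb C^n$. Let $A_0=\frac12\sum(x_jdy_j-y_jdx_j)$ and $\mu\ge1$. In the model, $\nabla=d-i\mu A_0$ and $Ju=(u,\mu^{-1/2}\nabla u)$. Let $\|\cdot\|_*$ be the norm dual to $\|J\cdot\|$ on $H^1_0(D)$.

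**Lemma 1.** Suppose $\mathsf a$ is holomorphic and bounded by $M$ on the ball of radius $4$ in $\mathbb C^{2n}$. Suppose $\|Jf\|\le M\|q(f,\cdot)\|_*$ for all $f$ supported in $|z|^2\le3/4$. Then
$$\|Ju\|_{D(0,1/2)}\le Ce^{-c\mu}\|Ju\|_D+C\|q(u,\cdot)\|_* ,$$
where $c$ and $C$ depend only on $n$ and $M$.

*Proof.* Let $R_\vartheta$ be pullback by $z\mapsto e^{i\vartheta}z$. It is unitary on functions and forms, and it commutes with $\nabla$. Decompose $u=\sum u_m$, with $R_\vartheta u_m=e^{im\vartheta}u_m$. Evaluating $\nabla u_m$ on the rotation field gives
$$\bigl|m-\mu|z|^2/2\bigr|\,|u_m|\le|\nabla u_m|. \tag{2}$$

Choose a smooth $\psi:\mathbb R\to[0,1]$, equal to $1$ below $3/8$ and to $0$ above $1/2$. Put
$$\Psi(s,t)=\psi\bigl(t+\tfrac18\sin 8(s-t)\bigr).$$
Then $\Psi=1$ for $t\le1/4$ and $\Psi=0$ for $t\ge5/8$. Also $|\partial_s\Psi|\le C$ and $|\partial_t\Psi|\le C|s-t|$. For small $\delta>0$ define, on functions and on forms,
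$$\mathsf Eu=\sum_m e^{\delta\mu\Psi(2m/\mu,\,|z|^2)}u_m .$$
Differentiation gives $J\mathsf E^{\pm1}u=\mathsf E^{\pm1}(Ju\pm\mathsf Ru)$, where
$$\mathsf Ru=\Bigl(0,\ \delta\mu^{1/2}\sum_m\partial_t\Psi\cdot u_m\,d|z|^2\Bigr).$$
By (2), $\|\mathsf Ru\|\le C\delta\|Ju\|$.

The family $R_\vartheta\mathsf aR_{-\vartheta}$ is holomorphic and bounded for $|\operatorname{Im}\vartheta|\le1$. Its Fourier coefficients $\mathsf a_k$ therefore have norm at most $Ce^{-|k|}$. They shift $m$ by $k$ and commute with radial functions. Hence
$$\|\mathsf E\mathsf a\mathsf E^{-1}-\mathsf a\|\le C\sum_ke^{-|k|}(e^{C\delta|k|}-1)\le C\delta .$$
It follows that $q(\mathsf E^{-1}f,\mathsf Ev)=q(f,v)+O(\delta)\|Jf\|\|Jv\|$.

Take a radial cutoff $\chi$, equal to $1$ for $|z|^2\le2/3$ and supported in $|z|^2\le3/4$. For $\delta$ small, the hypothesis applied to $f=\mathsf E\chi u$ gives
$$\|J\mathsf E\chi u\|\le2M\sup_{\|Jv\|\le1}|q(\chi u,\mathsf Ev)|.$$
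Since $\mathsf E=1$ near $\operatorname{supp}d\chi$, we have $q(\chi u,\mathsf Ev)=q(u,\chi\mathsf Ev)+O(\|Ju\|_D)$. The first term is at most $Ce^{\delta\mu}\|q(u,\cdot)\|_*$. Finally, $\mathsf E=e^{\delta\mu}$ on $D(0,1/2)$. ∎

**Lemma 2.** Let $q$ be stable on $D(x,\rho)$, where $\rho\le1$. Suppose that $B$ and $\mathsf a$ are there within $\beta$ of functions holomorphic and bounded by $M$ on the complex ball of radius $\rho$. Suppose also that $|B(x)^{-1}|\le M$ and $\sqrt p\,\beta\le c$. Then solutions satisfy
$$\|Ju\|_{D(x,c\rho)}\le C\bigl(e^{-cp\rho^2}+\sqrt p\,\beta\bigr)\|Ju\|_{D(x,\rho)},$$
with constants independent of $\rho$ and $p$.

*Proof.* We may assume that $x=0$, that $p\rho^2$ is large, and that the approximant $\tilde B$ is real at real points. In the radial gauge, $\nabla=d-ipA$ with
$$A(y)=\int_0^1s\,\iota_yB(sy)\,ds .$$
Define $\tilde A$ from $\tilde B$ by the same formula. Replacing $A$ and $\mathsf a$ by their approximants changes $J$ and $q$ by $O(\sqrt p\,\beta)$. This preserves stability, and makes $u$ a solution up to an error $C\sqrt p\,\beta\|Ju\|_{D(x,\rho)}$.

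The closed holomorphic form $d\tilde A$ is bounded on the complex ball of radius $\rho/2$, and equals $\tilde B(0)$ at $0$. Dilate by $\rho$ and run Moser's proof of the Darboux theorem in the complex domain. This gives a holomorphic embedding $\Theta$ of the ball of radius $4$ into the ball of radius $\rho/2$, real at real points, such that
$$\Theta(0)=0,\qquad \Theta^*d\tilde A=c_1\rho^2dA_0 ,$$
and such that $\rho^{-1}D\Theta$ and its inverse are uniformly bounded.

After a real gauge transformation, Lemma 1 applies with $\mu=c_1p\rho^2$. The test sections in the stability estimate can be cut off to $\Theta(D)$, because $\mu\ge1$. ∎

**Proposition 3.** Let $q$ be stable on an open set $\Omega\supset\bar U$. Let $B$ and $\mathsf a$ be $w$-regular near $\partial U$, uniformly in $p$. Then solutions in $\Omega$ satisfy $\|Ju\|_U\le e^{-c\Lambda}\|Ju\|_\Omega$.

*Proof.* Take $\rho=\delta w(\Lambda)/\Lambda$ with $\delta$ small and fixed. Then $p\rho^2=\delta^2w(\Lambda)$, and Lemma 2 applies with $\beta=e^{-cw(\Lambda)}$. A ball of radius $\rho$ is covered by boundedly many balls of radius $c\rho$. So, for $x$ in a fixed neighbourhood of $\partial U$,
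$$\|Ju\|_{D(x,c\rho)}\le e^{-c'w(\Lambda)}\sup_{d(x,y)\le\rho}\|Ju\|_{D(y,c\rho)} .$$
We iterate this a number of times comparable to $1/\rho$. This gives the bound $e^{-c\Lambda}\|Ju\|_\Omega$ on a smaller fixed neighbourhood $V$ of $\partial U$.

Choose $\chi\in C_c^\infty(\Omega)$ equal to $1$ on $U$, with $d\chi$ supported in $V$. Since $q(u,\chi v)=0$, we have $|q(\chi u,v)|\le C\|Ju\|_V\|Jv\|$. Stability applied to $\chi u$ finishes the proof. ∎

**Proof of Theorem A.** We use two known facts ([MM1, Corollary 1.2] and [MM2, Theorem 1.5.5]). First, $H\ge\tau-C/p$. Second, the spectrum of $Q$ lies in $[-C/p,C/p]\cup[c,\infty)$.

(1) The first fact makes the form of $H-\lambda$ coercive on a neighbourhood of $\bar U$. Apply Proposition 3.

(2) Let $\gamma$ be a small fixed circle about $0$, and write $IF=\frac1{2\pi i}\oint_\gamma F(z)\,dz$. Then $P=I(z-Q)^{-1}$. Integration by parts gives $\|Ju\|^2\le C\langle Qu,u\rangle+C\|u\|^2$. Together with the spectral gap, this makes the form of $z-Q$ stable on $X$, uniformly for $z\in\gamma$. Apply Proposition 3 to $(z-Q)^{-1}1_Ku$ on $X\setminus K$, and integrate over $\gamma$.

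(3) Put $\varphi=1-\delta(f-\lambda)$. For small $\delta$ we have $0\le\varphi\le1-c$ on a neighbourhood $\Omega$ of $\bar U$. Also $P\varphi u=u$.

Consider $F(z)=(z-Q)^{-1}\varphi u$ as a section with values in $L^2(\gamma)$. It satisfies $\|JF\|\le C\|u\|$ and $IF=u$, and it solves the local equation
$$(z-Q)F-\varphi\,IF=0 .$$
This equation is stable on $\Omega$. Indeed, suppose $F_1$ is supported in $\Omega$ and $(z-Q)F_1-\varphi IF_1=F_2$. Then
$$IF_1=P\varphi\,IF_1+I(z-Q)^{-1}F_2 .$$
As $|\varphi|\le1-c$ on $\Omega$, this bounds $\|IF_1\|$ by the dual norm of $F_2$. The stability of $z-Q$ then bounds $\|JF_1\|$. Now apply Proposition 3 to $F$. ∎

In the holomorphic setting, the mean value inequality in each variable gives
$$|P(x,y)|\le Cp^n\bigl\|1_{D(x,p^{-1/2})}\,P\,1_{D(y,p^{-1/2})}\bigr\|. \tag{3}$$

## 3. Proof of Theorem E

Kodaira's embedding gives an analytic positive metric $h_0$ on $L$. Embed $X$ analytically in some $\mathbb R^m$. Choose a smooth $f_0\ge0$ on $\mathbb R^m$ that has zero set $Z$ and is flat on $Z$.

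Whitney's approximation theorem [W] gives an analytic $f$ on $\mathbb R^m\setminus Z$ with $|\partial^\beta(f-f_0)|\le f_0/2$ whenever $|\beta|\le2/f_0$. Extended by zero, $f$ is smooth, flat on $Z$, and positive elsewhere. Since $Z$ has empty interior in $X$, the restriction $f|_X$ is analytic at no point of $Z$. Take $h=h_0e^{-\varepsilon f}$, with $\varepsilon$ small.

Every $x\in X$ has arbitrarily small neighbourhoods $U$ with $\partial U\cap Z=\emptyset$. This is clear for $x\notin Z$. For $x\in Z$, take a thin neighbourhood of a small relatively open and closed subset of $Z$ containing $x$.

Cover $X$ by finitely many such sets, each of diameter less than $\delta/2$. The data are analytic near each boundary. Theorem A(2) with $w(t)=t$, together with (3), gives the exponential bound.

If $Z=\{z_0\}$, take $f(x)=\exp(-|x-z_0|^{-2})$. The data then extend holomorphically, with uniform bounds, to the complex ball of radius $c\,d(x,z_0)$ about each $x\ne z_0$. It remains to treat $Cp^{-1/2}\le d:=d(x,y)\le\delta$.

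One of the spheres of radius $d/4$ or $d/2$ about $x$ stays at distance at least $d/8$ from $z_0$. Cover a shell of thickness $cd$ around that sphere by boundedly many balls, and apply Lemma 2 with $\rho\asymp d$ and $\beta=0$. The cutoff step of Proposition 3, applied to the resolvent, gives
$$\|1_{D(x,d/8)}P1_{D(y,d/8)}\|\le Ce^{-cpd^2}.$$
Now use (3). ∎

## 4. Three analytic lemmas

**Lemma 4 (Remez inequality).** Let $V\subset\mathbb R^m$ be a convex body inside the unit ball of a norm on $\mathbb C^m$. Let $F$ be holomorphic with $|F|\le1$ on the ball of radius $R\ge9$, and suppose $\max_V|F|\ge e^{-N}$. For $0<\delta\le1/2$,
$$\log|F|\ge-CN\Bigl(1+\frac{\log(m/\delta)}{\log R}\Bigr)$$
outside a subset of $V$ of relative measure $\delta$. The constant $C$ is absolute.

*Proof.* We use the ray argument of [BG]. Let $x$ maximize $|F|$ on $V$. In polar coordinates about $x$, any set of relative measure greater than $\delta$ has relative length greater than $\delta/m$ on some segment $[x,y]\subset V$.

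The function $f(t)=F(x+t(y-x))$ is holomorphic for $|t|<R':=(R-1)/2$. By Jensen's formula it has $k\le2N/\log R'$ zeros in $|t|<\sqrt{R'}$. Divide $f$ by the Blaschke product of these zeros for that disc. By Harnack's inequality, the quotient has modulus at least $e^{-3N}$ on $[0,1]$. By Cartan's lemma, the Blaschke product has modulus at least $(c\delta/m\sqrt{R'})^k$ outside a set of length $\delta/m$. ∎

Applying Lemma 4 along a chain of balls gives the following.

**(R)** Let $O\subset\mathbb R^m$ be a fixed bounded connected open set. Let $F$ be holomorphic on a fixed complex neighbourhood of $\bar O$, with $|F|\le e^N$ and $\sup_O|F|\ge e^{-N}$. Then $|F|\ge e^{-C_\delta N}$ outside a subset of $O$ of measure $\delta$.

We also use the two-constants theorem in the following form.

**(T)** If $F$ is holomorphic and $|F|\le1$ on $|t|<10$, then $|F(i)|\le\sup_{[-1,1]}|F|^c$.

**Lemma 5.** Let $O\Subset O'$ be bounded open sets, let $N\ge1$, and let
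$$\mathcal L=-\sum g^{jk}\partial_j\partial_k+N\sum b_j\partial_j+N^2b_0 .$$
Suppose the coefficients are holomorphic and uniformly bounded on a fixed complex neighbourhood of $\bar O'$. Suppose $(g^{jk})$ is real and uniformly positive at real points.

(a) If $|u|\le1$ and $|\mathcal Lu|\le\beta\le1$ on $O'$, then there is $F$, holomorphic on a fixed complex neighbourhood of $\bar O$, with $|F|\le e^{CN}$ and $\|u-F\|_{C^1(O)}\le e^{CN}\beta$.

(b) For $x\in O$ there is a solution of $\mathcal Lf=0$ on $D(x,c)$ with $f(x)=1$ and $\|f\|_{C^1}\le e^{CN}$.

*Proof.* Add variables $t\in\mathbb R^2$, and put
$$\mathcal L'=-\sum g^{jk}\partial_j\partial_k+\sum b_j\partial_j\partial_{t_1}+b_0\partial_{t_1}^2 .$$

(a) For a large constant $K$, the operator $\mathcal L'-K\Delta_t$ is strongly elliptic. By the Poincaré inequality in $t$, it is coercive on $H_0^1(O'\times\{|t|<1\})$. It maps $\tilde u=e^{N(t_1+it_2)}u$ to $e^{N(t_1+it_2)}\mathcal Lu$.

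Let $\tilde u_1\in H^1_0$ solve the same inhomogeneous equation. Interior estimates bound $\tilde u_1$ in $C^1$ by $Ce^N\beta$. The difference $\tilde u-\tilde u_1$ solves the homogeneous equation. By analytic elliptic estimates [MN], it extends to a fixed complex neighbourhood with bound $Ce^N$. Restrict it to $t=0$.

(b) Solve $\mathcal L'\tilde f=0$ by the linear Cauchy–Kovalevskaya theorem, with data $(e^{Nt_1},0)$ on a coordinate hyperplane through $x$. The solution exists on a fixed neighbourhood and is bounded by $e^{CN}$. By uniqueness and translation invariance in $t$, it has the form $e^{Nt_1}f$. ∎

From now on $g$ is analytic.

**Lemma 6.** For complex $|\xi_k|\le2$, the series (1) and its derivatives of order at most two are $w$-regular, uniformly in $\xi$.

*Proof.* Apply analytic elliptic estimates to $e^{\omega_kt}e_k$, which is harmonic on $X\times\mathbb R$. On complex balls of radius $r\le c$, they bound $e_k$ and these derivatives by $C(1+\omega_k)^Ce^{C\omega_kr}$.

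Take $r=cw(t)/t$ with $c$ small. For $\omega_k\le t$ we have $C\omega_kr\le w(\omega_k)/2+C$. By Weyl's law, the terms with $\omega_k\le t$ have a bounded holomorphic sum. The remaining terms sum to $O(e^{-w(t)/2})$ at real points. ∎

So Theorem A applies uniformly in $\xi$. Together with (3), it gives the upper bound in Theorem C.

For Theorem B, fix small balls $U_\pm=D(x_\pm,r_0)$ with disjoint closures. For small $\varepsilon$, every $\xi$ gives a mirror double well. There is also a fixed $E$ with $\min\tau<E-c$, and with $\tau>E+c$ outside $D(x_\pm,r_0/2)$. Take $\chi_+\in C_c^\infty(U_+;[0,1])$ equal to $1$ near $\bar D(x_+,r_0/2)$.

Let $T$ be the antiunitary involution on sections induced by $\sigma$. Choose a normalized ground state with $T\psi=\psi$. By Proposition 3, $\chi_+\psi$ and $T\chi_+\psi$ are disjointly supported quasimodes for $\lambda_1$, with error $e^{-c\Lambda}$. The min–max principle gives the upper bound in Theorem B.

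## 5. Reduction to one perturbation

Write $F\lesssim G$ for $F\le p^CG$. Fix a base point $\xi$; constants will be uniform in $\xi$. For a constant $\alpha$, let $\mathcal B$ be the complex span of the $e_k$ with $\omega_k\le p^\alpha$, with the norm
$$\Bigl\|\varepsilon\sum\zeta_ke^{-w(\omega_k)}e_k\Bigr\|=\max|\zeta_k| .$$
For small $\varepsilon$ this norm dominates the $C^1$ norm. We define an amplitude $S(a)$ in each problem. It is holomorphic and $\lesssim1$ for $\|a\|_{C^1}\le p^{-5}$.

**Bergman problem.** Let $P_a(x,y)$ be the kernel of $(Pe^{-pa}P)^{-1}$ on the range of $P$. Put $S(a)=P_a(x_0,y_0)$. For real $a$, $|S(a)|$ is within a factor $2$ of the modulus of the Bergman kernel of the perturbed metric.

**Magnetic problem.** Call $\xi$ *admissible* at level $p$ if $\lambda_2\le E$ and $\lambda_3-\lambda_2\ge p^{-2}$. Let $H_a$ be the operator of the form
$$p^{-1}\langle(\nabla-ipa)u,(\nabla-ip\bar a)v\rangle .$$
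It depends holomorphically on $a$. For admissible $\xi$, integrate its resolvent over the circle $|z-\lambda_1|=p^{-2}/2$. This gives a holomorphic rank-two projection $\Pi_a$. Put
$$\lambda_a=\tfrac12\operatorname{tr}H_a\Pi_a,\qquad S(a)=(H_a-\lambda_a)\Pi_a .$$
For real $a$, $\|S(a)\|$ is half the splitting.

In the Bergman problem, we call every $\xi$ admissible.

**Proposition 7.** There are $\alpha$ and $K$ such that, for large $p$ and admissible $\xi$,
$$\sup\{\|S(a)\|:a\in\mathcal B,\ \|a\|\le2p^{-8}\}\ge e^{-K\Lambda}.$$

**Proof of Theorems B and C, assuming Proposition 7.** Condition on the $\xi_k$ with $\omega_k>p^\alpha$. At most $p^C$ coordinates remain. Divide their range into cubes of half-side $p^{-7}$.

Consider a cube whose centre is admissible, and take that centre as base point. Proposition 7 gives a good complex perturbation $a=a_1+ia_2$. Apply (T) to a matrix element of $S(a_1+ta_2)$. This gives a real point of the cube where that matrix element has modulus at least $e^{-C\Lambda}$.

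Now apply Lemma 4 with $R=p^2$ and $\delta=p^{-2}$. It shows that $\|S\|\ge e^{-C'\Lambda}$ outside a fraction $p^{-2}$ of the cube. By the Borel–Cantelli lemma, almost surely the lower bound holds for all large $p$ at which the cube containing $\xi$ has an admissible centre.

In the magnetic problem, [K2, Theorem 1.1] gives
$$\lambda_j=\min\tau+\mu_j/p+O(p^{-3/2}).$$
Here the $\mu_j$ are the eigenvalues of a direct sum of two model operators, one for each well, and each has a simple lowest eigenvalue [K1]. Thus $\mu_3>\mu_1$, while our upper bound forces $\mu_2=\mu_1$. Moving to the centre of the cube changes $\lambda_2$ and $\lambda_3$ by $O(p^{-6})$. So for every $\xi$, the centre is admissible for all large $p$. ∎

**Proof of Corollary D.** Given smooth data, choose $w=\ell(t)\log t$ with $\ell$ growing so slowly that the data are $w$-regular and $\ell(p)=o(A_p^2)$. Then
$$\tfrac12\ell(\sqrt p)\le\frac{\Lambda^2}{p\log p}\le\ell(p).$$
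Theorems B and C give the upper bound, and letting $\varepsilon\to0$ gives density. For each $p$ the strict lower bound is an open condition, so Baire's theorem gives the residual set. ∎

## 6. Proof of Proposition 7

A dot denotes the derivative in $a$ along a direction $b$. Fibres of $L^p$ at fixed points are identified unitarily with $\mathbb C$. We define an operator $\mathcal P$ and a density $j$ in each problem.

- In the Bergman problem, $\mathcal P=p^{-1}\bar\partial^*\bar\partial$ and $j(u,v)=pe^{-pa}u\bar v$.
- In the magnetic problem, $\mathcal P=H_a-\lambda_a$ and, in a gauge with $\nabla=d-ipA$,
$$j(u,v)=i(\bar v\,du-u\,d\bar v)+2p(A+a)u\bar v .$$

In the magnetic problem, $\langle\dot H_bu,v\rangle=\int b\cdot j(u,v)$. With $F=u\bar v$, direct differentiation gives
$$F\,dj-dF\wedge j=2pF^2\,d(A+a). \tag{4}$$
So in a nonzero field, the current cannot be small throughout a region where $u$ and $v$ overlap.

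### 6.1. States localized in one well

Consider the magnetic problem. The bilinear form $[f_1,f_2]=\langle f_1,Tf_2\rangle$ is symmetric, and the transpose of $H_a$ for it is $H_{-\sigma^*a}$. In particular $H_a$ is symmetric when $\sigma^*a=-a$.

Put $\chi=\chi_+-\chi_+\circ\sigma$ and $Z_a=\Pi_a\chi\Pi_a$. First let $a\in\mathcal B$ be real, with $\|a\|\le p^{-5}$. By Proposition 3 and the gap, multiplication by $\chi$ preserves the range of $\Pi_a$ up to $e^{-c\Lambda}$. Hence $Z_a^2=\Pi_a+O(e^{-c\Lambda})$.

Since $Z_a$ anticommutes with $T$, it has simple eigenvalues near $\pm1$, and $T$ exchanges their orthogonal eigenlines. Let $u_0$ be a unit eigenvector of $Z_0$ for the eigenvalue near $1$.

For complex $a$, apply the Riesz projections of $Z_a$ near $1$ and $-1$ to $u_0$ and $Tu_0$ respectively. This gives a holomorphic basis $u_a,u_a^-$ of the range of $\Pi_a$. The identities $[u_a,u_a]=[u^-_a,u^-_a]=0$ hold for real $a$, and hence for all $a$. Therefore
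$$\Pi_af=\frac{[f,u_a^-]\,u_a+[f,u_a]\,u_a^-}{[u_a,u_a^-]},\qquad [u_a,u_a^-]=1+o(1). \tag{5}$$

Elliptic estimates give $|u_a|,|u_a^-|\lesssim1$. Moreover, for $a\in\mathcal B$ with $\|a\|\le p^{-7}$,
$$|u_a|\le e^{-c\Lambda}\quad\text{outside }U_+ . \tag{6}$$
For real $a$ this follows from $\|\chi u_a-u_a\|\le e^{-c\Lambda}$ and polynomial bounds on derivatives. For complex $a$ it then follows from (T).

Put $v_a=Tu_a$. Then $|v_a(y)|=|u_a(\sigma y)|$, and
$$\mathcal Pu=Su,\qquad \mathcal P^*v=TSu,\qquad\langle u,v\rangle=\langle\dot u,v\rangle=0 .$$
Differentiate the first identity, and then pair the result with $v$:
$$\mathcal P\dot u=-\dot Hu+\dot\lambda u+(Su)^{\displaystyle\cdot},\qquad
\langle\dot Hu,v\rangle=\langle(Su)^{\displaystyle\cdot},v\rangle-\langle\dot u,TSu\rangle. \tag{7}$$
For any 1-form $b$, put $b^\circ=b-\sigma^*b$. Transposition gives
$$\langle\dot H_{b^\circ}u,v\rangle=2\int b\cdot j(u,v). \tag{8}$$

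In the Bergman problem we put $b^\circ=b$ and $u_a=P_a(\cdot,y_0)$. Then
$$\dot u(x')=\int b\,j\bigl(u,P_{\bar a}(\cdot,x')\bigr). \tag{9}$$
The diagonal asymptotics [MM2, Theorem 4.1.1] give $|P_a|\lesssim1$ and $|P_a(x,x)|\ge1$.

### 6.2. The analytic case

Let $w(t)=t$ and $\alpha=2$. Suppose Proposition 7 fails for a given $K$. Let $j=j(u_0,v_0)$, where $v_0=P(\cdot,x_0)$ in the Bergman problem. Cauchy's inequality, with (7) or (9), gives
$$|\langle j,e_k\rangle|\lesssim e^{\omega_k-Kp}\qquad(\omega_k\le p^2).$$
In the magnetic problem, (8) shows that $\sigma^*j=-j$. So in both problems the $e_k$ suffice to expand $j$.

Apply Lemma 5(a) with $N=p$ and $\beta=0$ to eigensections, in radial gauges. It shows that $u_0$, $v_0$ and $j$ extend to fixed complex neighbourhoods with bound $e^{Cp}$. Hence $\|\Delta^lj\|\le e^{Cp}(Cl)^{2l}$, and so $|\langle j,e_k\rangle|\le e^{Cp-c\omega_k}$. Splitting the expansion at $\omega_k=Kp/2$ gives
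$$\|j\|\le e^{Cp-cKp}.$$

On the other hand, (R) along chains of balls gives a point where $|u_0|$ and $|v_0|$ are both at least $e^{-Cp}$. By the definition of $j$, or by (4), $|j|+|dj|\ge e^{-Cp}$ at that point. The derivative bounds then give $\|j\|\ge e^{-Cp}$. For large $K$ this is a contradiction.

### 6.3. A small scatterer

From now on $w(t)\ne t$, so $w(\Lambda)=o(\Lambda)$.

**Lemma 8.** There are $\delta_0\in(0,1)$ and $C_0$ with the following property. Fix $\delta\le\delta_0$. Let $\Lambda\le\nu\le p^{\alpha-2/\theta}$, and put $N=\delta w(\nu)$ and $r=N/\nu$. Let $a\in\mathcal B$ with $\|a\|\le p^{-7}$. Suppose that on $D(x,2r)$
$$|u|,|v|\le e^{4N},\qquad|\mathcal Pu|,|\mathcal P^*v|\le e^{-C_0N}.$$
Suppose also that $|u|$ and $|v|$ each reach $e^{-N}$ somewhere in $\bar D(x,r)$.

Then for large $p$ there is $b$, supported in $\bar D(x,r)$, with
$$\|b\|_{C^1}\le1,\qquad\Bigl|\int b\cdot j(u,v)\Bigr|\ge e^{-C_0N}.$$
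Moreover, $b^\circ$ is within $e^{-p^2}$ in $C^1$ of an element of $\mathcal B$ of norm at most $e^{C_\delta N}$. The constants $\delta_0,C_0,C_\delta$ do not depend on $\alpha$ or $\nu$.

*Proof.* In this proof $C$ is independent of $C_0$ and $\delta$. We have $pr^2\le N$ and $\log p=o(N)$. Use normal coordinates and the radial gauge at $x$, and dilate $D(x,r)$ to the unit ball.

Apply $w$-regularity with $t=\nu$. If $\delta_0$ is small in terms of $C_0$, we get holomorphic approximants of $A$ and $a$ on the complex ball of radius $4r$, with error at most $e^{-C_0N}$. By interpolation, we may take this error in $C^1$. With these approximants, $pr^2\mathcal P$ and its adjoint have the form in Lemma 5.

By Lemma 5(a), $u$ and $v$ are within $e^{(C-C_0)N}$ in $C^1$ of functions $\tilde u,\tilde v$ that are holomorphic near the closed unit ball and bounded by $e^{CN}$. By (R), $|\tilde u\tilde v|\ge e^{-CN}$ somewhere in $D(x,r/2)$.

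Form $\tilde j$ from all these approximants. It has a holomorphic extension bounded by $e^{CN}$. By its definition, or by (4), $|\tilde j|+|d\tilde j|\ge e^{-CN}$ at that point. Hence
$$\int_{D(x,3r/4)}|\tilde j|^2\ge e^{-CN}.$$
Take $b=e^{-CN}\psi\,\overline{\tilde j}$, where $0\le\psi\le1$ equals $1$ on $D(x,3r/4)$ and is supported in $\bar D(x,r)$. For $C_0$ large, the error $j-\tilde j$ is too small to matter, and the first assertion follows.

It remains to choose $\psi$. Fix $1<s<1/\theta$. Convolve the indicator of $D(x,7r/8)$ with $\lceil N\rceil$ copies of a Gevrey-$s$ mollifier of radius $r/(8\lceil N\rceil)$. Distribute derivatives evenly among the copies, and use Cauchy's estimates for $\tilde j$. In the original coordinates this gives
$$|\partial^\beta b|\le\bigl(C\nu(1+l/N)^s\bigr)^{|\beta|}\qquad(|\beta|\le l).$$
Since $\Delta$ has analytic coefficients, $\|\Delta^{l/2}b\|\le C(C\nu(1+l/N)^s)^l$ for even $l$. Optimizing in $l$,
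$$|\langle b,e_k\rangle|\le\exp\bigl(CN-cN(\omega_k/\nu)^{1/s}\bigr).$$
Also $w(\omega_k)\le\delta^{-1}N(1+(\omega_k/\nu)^\theta)$, and $\theta<1/s$. So the truncation of $b^\circ$ to $\omega_k\le p^\alpha$ has the stated norm and the stated error. ∎

**Parameters.** Below we first fix $\delta$ and a constant $M$, and then a large constant $\kappa$. We put
$$\nu=\kappa\Lambda,\qquad N=\delta w(\nu),\qquad r=N/\nu,\qquad \alpha=M+2/\theta,\qquad\eta=p^{-8}.$$
Note that $N\ge\delta w(\Lambda)$ and $r\le\kappa^{\theta-1}w(\Lambda)/\Lambda$.

We will also use Lemma 5 on the larger balls of radius $O(Mr)$, with a smaller parameter.

**(L)** Let $N_1=\delta_1w(\Lambda)$. Once $\kappa$ is large, $p(Mr)^2\le N_1$, and regularity with $t=\Lambda$ applies on balls of radius $10Mr$. So Lemma 5 applies there with parameter $N_1$, after changing the coefficients by $e^{-cw(\Lambda)}$. For any constant $C$ depending only on $M$ and the data, we may choose $\delta_1$, before $\kappa$, so that $CN_1\le\min(N,cw(\Lambda))$.

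**Cauchy's inequality.** Let $\|a\|\le t$ and $t'=t+p^{-2}\eta$. Let $F$ be holomorphic and $\lesssim1$ on the $C^1$ ball of radius $p^{-5}$. For the direction $b^\circ$ from Lemma 8,
$$|\dot F(a)|\le e^{(C_\delta+1)N}\sup_{\|a'\|\le t'}|F(a')|+e^{-p^2/2}. \tag{10}$$

### 6.4. The Bergman problem

Take $\delta=\delta_0$ and $M=C_0+C_\delta+3$. Define
$$m(t)=\max\{|u_a(x)|\,e^{-\nu d(x,x_0)}:\|a\|\le t,\ x\in X\}.$$
We have $m(0)\ge e^{-\nu\operatorname{diam}X}$ and $m(\eta)\lesssim1$. Dividing $[0,\eta]$ into $p^2$ equal intervals, we find one, $[t,t']$, with $m(t')\le2m(t)$.

Let $(a,x)$ attain $m(t)$, and write $u=u_a$. Then $|u|\le e^{2N}|u(x)|$ on $D(x,2r)$. Let $x'$ lie on a minimizing geodesic from $x$ to $x_0$, at distance $\min(Mr,d(x,x_0))$ from $x$.

The holomorphic section $v=P_{\bar a}(\cdot,x')$ satisfies $|v|\lesssim1$ and $|v(x')|\ge1$. By (L) and (R), $\sup_{D(x,r)}|v|\ge e^{-N}$. Apply Lemma 8 to $u/|u(x)|$ and $v$. By (9), $|\dot u(x')|\ge e^{-C_0N}|u(x)|$. By (10),
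$$\sup_{\|a'\|\le t'}|u_{a'}(x')|\ge e^{-(M-1)N}|u(x)| .$$

If $d(x,x')=Mr$, this gives $m(t')\ge e^Nm(t)$, which is false. Hence $x'=x_0$. Since $|u(x)|\ge m(0)$, Proposition 7 follows in this case.

### 6.5. The magnetic problem

Take $\delta=\delta_0/(C_0+4)$ and $M=C_0+C_\delta+5$. Put $K=\kappa\operatorname{diam}X+3$, and suppose that
$$\|S(a)\|\le e^{-K\Lambda}\qquad\text{for all }\|a\|\le2\eta .$$
Call a quantity *negligible* if it is $O(e^{-(K-1)\Lambda})$. For $\|a\|\le\eta$, the sections $\mathcal Pu$ and $\mathcal P^*v$ are negligible in sup norm.

The directions $b^\circ$ used below cost only a factor $e^{O(w(\Lambda))}=e^{o(\Lambda)}$ in (10). So $(Su)^{\displaystyle\cdot}$ is negligible too. By (7) and (8),
$$\int b\cdot j(u_a,v_a)\quad\text{is negligible.} \tag{11}$$

Define
$$m(t)=\max\{|u_a(x)|\,|v_a(y)|\,e^{-\nu d(x,y)}:\|a\|\le t,\ x,y\in X\}.$$
Then $m(0)\ge ce^{-(K-3)\Lambda}$ and $m(\eta)\lesssim1$. As before, choose $t$ with $t'\le\eta$ and $m(t')\le2m(t)$. Every amplitude by which we divide below is at least $e^{-(K-2)\Lambda}$, so negligible errors stay $O(e^{-\Lambda})$.

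**Step 1: the two states do not overlap.** Let $\nu'\ge\nu$ satisfy $w(\nu')\le Mw(\nu)$. Then $\nu'\le\nu^M\le p^M$. Put $N'=\delta_0w(\nu')$. We claim that
$$|u_a(x)||v_a(y)|\le e^{-N'}m(t')\qquad\text{if }\|a\|\le t'\text{ and }d(x,y)\le N'/\nu'. \tag{12}$$
Suppose not. The definition of $m(t')$ then gives $|u_a|\le e^{4N'}|u_a(x)|$ and $|v_a|\le e^{4N'}|v_a(y)|$ on $D(x,2N'/\nu')$. Lemma 8, with parameters $\delta_0$ and $\nu'$, produces $b$ with
$$\Bigl|\int b\cdot j(u_a,v_a)\Bigr|\ge e^{-(C_0+1)N'}m(t').$$
This contradicts (11).

**Step 2: the maximum.** Let $(a,x,y)$ attain $m(t)$. Write $u=u_a$, $v=v_a$ and $d=d(x,y)$. Replacing $(x,y)$ by $(\sigma y,\sigma x)$ if necessary, we may assume $|v(y)|\le|u(x)|$. Maximality gives, for all $z$,
$$|u(z)|\le|u(x)|\,e^{\nu(d(z,y)-d)},\qquad|v(z)|\le|u(x)|\,e^{\nu(d(x,z)-d)}. \tag{13}$$
By (12) with $\nu'=\nu$, we have $d>(C_0+4)r$.

Let $x'$ lie on a minimizing geodesic from $x$ to $y$, at distance $R=\min(d,Mr)$ from $x$. By (13),
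$$|u(x')|\le e^{-(C_0+4)N}|u(x)|,\qquad\sup_{D(\sigma x,2r)}|u|\le e^{-(C_0+2)N}|u(x)|. \tag{14}$$
Moreover,
$$Y:=\sup_{\|a'\|\le t'}|u_{a'}(x')||v_{a'}(y)|\le2e^{-MN}|u(x)||v(y)|. \tag{15}$$
If $R=Mr$, this follows from $m(t')\le2m(t)$. If $x'=y$, it follows from (12) with $w(\nu')=Mw(\nu)$.

**Step 3: a Green function.** Put $G=(\mathcal P+\Pi_a)^{-1}$. By the gap and elliptic estimates, $G$ has norm $\lesssim1$ on $C^0$. Define $\Gamma$ by $(Gf)(x')=\langle f,\Gamma\rangle$. Its total mass is $\lesssim1$.

We have $G\mathcal P=1-\Pi_a+GS$. By (5), $\mathcal P^*\Gamma$ is therefore the Dirac mass at $x'$ minus a section $\varpi$ with
$$|\varpi(z)|\lesssim|u(x')|+|v(z)|+e^{-K\Lambda}.$$
On $D(x',4R)$ we have $|v|\le e^{-c\Lambda}$. Indeed, if this ball misses $U_-$, use (6). Otherwise $x\notin U_+$, and we use (6) together with (13). With (14), it follows that $|\varpi|\le e^{-C_0N}$ on this ball. Interior estimates then give $|\Gamma|\lesssim1$ on each shell $cR\le d(\cdot,x')\le3R$.

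By (L) and Lemma 5(b), there is a section $f$ on a ball $D(x',3c_1R)$, with $c_1\le1/4$, such that
$$f(x')=1,\qquad\|f\|_{C^1}\le e^{CN_1},\qquad|\mathcal Pf|\le e^{CN_1-cw(\Lambda)} .$$
Let $\psi$ be a cutoff equal to $1$ on $D(x',c_1R)$ and supported in $D(x',2c_1R)$. Testing the equation for $\Gamma$ against $\psi f$ gives
$$1=\langle[\mathcal P,\psi]f,\Gamma\rangle+o(1).$$
So $|\Gamma|\ge e^{-CN_1}$ somewhere on $\operatorname{supp}d\psi$.

Now apply Lemma 5(a) and (R) on the connected shell $c_1R/2<d(\cdot,x')<2R$. Since $r/R\ge1/M$, the constants depend only on $M$ and the data. By the choice of $\delta_1$ in (L),
$$\sup_{D(x,r)}|\Gamma|\ge e^{-CN_1}\ge e^{-N}.$$

**Step 4: the contradiction.** Apply Lemma 8 to $u/|u(x)|$ and $\Gamma$, and differentiate in the resulting direction $b^\circ$. Since $[\dot u,u]=0$, formula (5) shows that $\Pi_a\dot u$ is a multiple of $u$. So (7) gives
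$$\dot u=-G\dot H_bu+G\dot H_{\sigma^*b}u+\zeta u+\text{negligible},\qquad|\zeta|\lesssim1 .$$
At $x'$, the first term has modulus at least $e^{-C_0N}|u(x)|$. By (14) and interior gradient estimates, the next two terms are $\lesssim e^{-(C_0+2)N}|u(x)|$ there. Therefore
$$|\dot u(x')|\ge\tfrac12e^{-C_0N}|u(x)|. \tag{16}$$
The same formula gives $|\dot u(x)|\lesssim e^{2N}|u(x)|$.

Apply (10) to the holomorphic function $a'\mapsto u_{a'}(x)u_{a'}(\sigma y)$. It is bounded by $2|u(x)||v(y)|$ for $\|a'\|\le t'$. We get
$$|\dot u(\sigma y)|\le e^{(C_\delta+3)N}|v(y)| .$$
Next apply (10) to $a'\mapsto u_{a'}(x')u_{a'}(\sigma y)$, which is bounded by $Y$. Using (15),
$$|\dot u(x')||v(y)|\le2e^{(C_\delta+3)N}Y+e^{-p^2/2}\le5e^{-(C_0+2)N}|u(x)||v(y)| .$$
This contradicts (16). Proposition 7 is proved, and with it Theorems B and C. ∎

## References

- [BG] Yu. Brudnyi, M. Ganzburg, *On an extremal problem for polynomials in $n$ variables*, Math. USSR Izv. 7 (1973).
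- [C1] M. Christ, *Slow off-diagonal decay for Szegő kernels associated to smooth Hermitian line bundles*, Contemp. Math. 320 (2003).
- [C2] M. Christ, *Upper bounds for Bergman kernels associated to positive line bundles with smooth Hermitian metrics*, arXiv:1308.0062.
- [C3] M. Christ, *Off-diagonal decay of Bergman kernels: on a conjecture of Zelditch*, arXiv:1308.5644.
- [D] A. Deleporte, *Toeplitz operators with analytic symbols*, arXiv:1812.07202.
- [E] L. Erdős, *Gaussian decay of the magnetic eigenfunctions*, Geom. Funct. Anal. 6 (1996).
- [FGMR] S. Fournais, Y. Guedes Bonthonneau, L. Morin, N. Raymond, *Tunneling between magnetic wells in two dimensions*, arXiv:2502.17290.
- [FMR] S. Fournais, L. Morin, N. Raymond, *Purely magnetic tunnelling between radial magnetic wells*, preprint (2023).
- [FSW1] C. Fefferman, J. Shapiro, M. Weinstein, *Magnetic double-wells: absence of tunneling*, arXiv:2509.02857.
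- [FSW2] C. Fefferman, J. Shapiro, M. Weinstein, *Magnetic double-wells: lower bounds on tunneling*, arXiv:2511.13470.
- [GRV] Y. Guedes Bonthonneau, N. Raymond, S. Vũ Ngọc, *Exponential localization in 2D pure magnetic wells*, arXiv:1910.09261.
- [HM] B. Helffer, A. Mohamed, *Semiclassical analysis for the ground state energy of a Schrödinger operator with magnetic wells*, J. Funct. Anal. 138 (1996).
- [HX] H. Hezari, H. Xu, *Quantitative upper bounds for Bergman kernels associated to smooth Kähler potentials*, arXiv:1807.00204.
- [K1] Yu. Kordyukov, *Semiclassical spectral analysis of Toeplitz operators on symplectic manifolds: the case of discrete wells*, arXiv:1809.06799.
- [K2] Yu. Kordyukov, *Semiclassical eigenvalue asymptotics for the Bochner Laplacian of a positive line bundle on a symplectic manifold*, arXiv:1908.01756.
- [K3] Yu. Kordyukov, *Exponential localization for eigensections of the Bochner–Schrödinger operator*, arXiv:2404.19684.
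- [MM1] X. Ma, G. Marinescu, *The spin$^c$ Dirac operator on high tensor powers of a line bundle*, Math. Z. 240 (2002).
- [MM2] X. Ma, G. Marinescu, *Holomorphic Morse Inequalities and Bergman Kernels*, Birkhäuser, 2007.
- [MN] C. Morrey, L. Nirenberg, *On the analyticity of the solutions of linear elliptic systems of partial differential equations*, Comm. Pure Appl. Math. 10 (1957).
- [Ta] D. Tartakoff, *The local real analyticity of solutions to $\Box_b$ and the $\bar\partial$-Neumann problem*, Acta Math. 145 (1980).
- [Tr] F. Treves, *Analytic hypo-ellipticity of a class of pseudodifferential operators with double characteristics and applications to the $\bar\partial$-Neumann problem*, Comm. Partial Differential Equations 3 (1978).
- [W] H. Whitney, *Analytic extensions of differentiable functions defined in closed sets*, Trans. Amer. Math. Soc. 36 (1934).
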